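\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\usepackage[round]{natbib}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\kb{\bar{k}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}

\title{Tail inequalities for sums of random matrices with\\
the rank of one summand in place of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Chernoff, Bernstein and Khintchine inequalities for sums of
independent random matrices in which the logarithm of the dimension is
replaced by the logarithm of the rank $r$ of a single summand.
The only additional terms are moments of scalar sums, obtained by testing the
summands against one fixed vector.
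The bounds hold for every rank with universal constants, and their dependence
on $r$ is optimal.
In particular, a $d\times d$ Gaussian series with matrix variance $\sigma^2$
and weak variance $\sigma_*^2$ has expected norm
$O(\sigma\sqrt{\log(er)}+\sigma_*\sqrt{\log(ed)})$.
One ingredient is a matrix discrepancy bound of the optimal order
$\sigma\sqrt{\log(er)}$.
We apply the results to block matrices, to principal component analysis with
matrix-valued observations, and to approximate multiplication of block
matrices.
\end{abstract}

\section{Introduction}

The matrix exponential moment method~\citep{AW02,Tropp12} transfers the
classical tail inequalities to sums of $d\times d$ random matrices, at the cost
of a factor $d$ in the probability.
\citet{HKZ11} showed that $d$ can be replaced by the effective rank $\kb$, the
ratio of the trace of the variance matrix to its norm
\citep[see also][]{Minsker17}.
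If the summands have norm at most $b$ and the variance matrix has norm
$\sigma^2$, the resulting estimate for the sum has order
$\sigma\sqrt{\log\kb}+b\log\kb$.

The logarithm is often too pessimistic.
Hsu, Kakade and Zhang illustrated this with sample covariance matrices, related
the loss to asymptotic freeness, and left a formal account of it open.
The logarithm pays for two different things.
One is a union bound over directions, which is the whole story for diagonal
matrices.
The other is the ability of the summands to reinforce each other in a direction
that depends on all of them.

In this paper we separate the two effects, and show that the second costs only
the logarithm of the rank of \emph{one summand}.
For instance, let $S$ be a sum of independent positive semidefinite matrices
$X_i$ of norm at most $b$ and rank at most $r$, and let $\kb$ be the effective
rank of $\E S$.
For $t\ge 2+\log(r\kb)$ we prove that, with probability at least $1-e^{-t}$,
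\[
\|S-\E S\|\le C\Bigl(\sqrt{b\,\|\E S\|\log(er)}+b\log(er)
+\sup_{|u|=1}\Bigl\|\sum_i\eps_i\,u^\top X_iu\Bigr\|_{L_t}\Bigr).
\]
Here the $\eps_i$ are random signs and $C$ is universal.
The supremum is outside the expectation, so the last term is a question about
sums of independent real random variables.
The rank can be replaced by the trace quantity $\tr(X_i)/b$.
When $r$ is comparable to $\kb$ the result gives back the usual matrix bound,
and it can be much stronger whenever $\log r\ll\log\kb$.
The price is that our constants are not explicit, and that we require
independence where the exponential moment method allows martingales.

Several earlier lines of work reduce the logarithm in other ways.
\citet{MZ11} treat i.i.d.\ summands of low rank, and replace the dimension by
the number of summands.
For sample covariance matrices the logarithm has been removed under moment
assumptions~\citep{LPRT05,Tikhomirov18,AZ22}.
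For independent entries it has been moved onto scalar quantities by
\citet{BvH16} and, up to a triple logarithm, by \citet{Latala24}.
These are all statements about summands of rank one or two.
For general Gaussian matrices, \citet{Tropp18}, \citet{BBvH23} and
\citet{BKNPW26} move the logarithm onto parameters that measure
noncommutativity, and \citet{BrvH24} and \citet{Tropp26} transfer Gaussian
bounds to independent sums with an error of at least $b\log d$.
It was once conjectured that every Gaussian series has norm
$O(\sigma+\sigma_*\sqrt{\log d})$, where $\sigma_*^2$ is the largest variance in
a fixed direction; this was disproved by \citet{BBvH23}.
Our results determine how far it can fail: the first term must be multiplied by
$\sqrt{\log(er)}$, and nothing else has to change.

\section{Preliminaries}

Matrices are real, symmetric and of finite size unless stated otherwise, and no
bound depends on the size.
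We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_{S_q}$ for the spectral,
Frobenius and Schatten norms, $|u|$ for the Euclidean norm, and
$\|Y\|_{L_p}:=(\E\|Y\|^p)^{1/p}$.
The $\eps_i$ are independent uniform signs, independent of everything else.
The letters $c,C$ denote positive universal constants that may change from line
to line.
Throughout, $r\ge1$ and $\ell:=\log(er)$.

It is convenient to use a fractional notion of rank.
Let $H=\sum_js_je_je_j^\top$ be a spectral decomposition with all $s_j\neq0$.
An \emph{$r$-proxy} for $H$ is a matrix
\[
V=\sum_j\frac{s_j^2}{\pi_j}\,e_je_j^\top,
\qquad\text{where } 0<\pi_j\le1 \text{ and } \sum_j\pi_j\le r .
\]
Always $V\succeq H^2$.
If $\rank H\le r$, then $H^2$ is an $r$-proxy.
If $0\preceq H\preceq bI$ and $\tr H\le rb$, then $bH$ is an $r$-proxy.

For fixed elements $H_1,\dotsc,H_n$ of a normed space and $k\ge1$, put
\[
Z:=\sum_i\eps_iH_i,\qquad
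\Gamma_k:=\max\Bigl\{\Bigl\|\sum_ih_iH_i\Bigr\| :
\max_i|h_i|\le1,\ \sum_ih_i^2\le k\Bigr\}.
\]
Note that $\Gamma_k\le\Gamma_m\le\sqrt{m/k}\,\Gamma_k$ for $m\ge k$.
We use the following standard facts.
\begin{enumerate}
\item[(a)] For $p\ge1$, we have
$c\,\Gamma_p\le\|Z\|_{L_p}\le C(\E\|Z\|+\Gamma_p)$ \citep{DMS93}.
\item[(b)] A polynomial $f$ of degree at most $k$ in the signs, with values in a
Euclidean space, satisfies $\|f\|_{L_q}\le(q-1)^{k/2}\|f\|_{L_2}$ for $q\ge2$
\citep[Chapter~9, together with Minkowski's inequality]{ODonnell14}.
\item[(c)] For independent random vectors $Y_i$,
$\|\sum_i(Y_i-\E Y_i)\|_{L_p}\le2\|\sum_i\eps_iY_i\|_{L_p}$.
Multiplying the $H_i$ by numbers in $[-1,1]$ does not increase $\|Z\|_{L_p}$.
If $\Phi$ is $\theta$-Lipschitz and $\Phi(0)=0$, then for any bounded real
functions $c_i$,
\[
\Bigl\|\sup_u\Bigl|\sum_i\eps_i\Phi(c_i(u))\Bigr|\Bigr\|_{L_p}
\le2\theta\Bigl\|\sup_u\Bigl|\sum_i\eps_ic_i(u)\Bigr|\Bigr\|_{L_p}
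\]
\citep[Lemma~6.3 and Theorems~4.4 and~4.12]{LT91}.
\end{enumerate}

The factor $\sqrt\ell$ enters our bounds through the next two results.
The first says that $\Gamma_k$ accounts for a factor $k$ in the effective rank.
For $k=1$ it is the expectation bound that follows from \citet{HKZ11}.
It is proved in Appendix~\ref{app:outliers}.

\begin{lemma}\label{lem:outliers}
Let $k,\rho\ge1$.
If $\|\sum_iH_i^2\|\le\sigma^2$ and $\tr\sum_iH_i^2\le\rho k\sigma^2$, then
\[
\E\|Z\|\le C\bigl(\sigma\sqrt{\log(e\rho)}+\Gamma_k\bigr).
\]
\end{lemma}

The second is a discrepancy bound, proved in Appendix~\ref{app:disc}.

\begin{theorem}\label{thm:disc}
Let $V_i$ be an $r$-proxy for $H_i$, and let $x\in[-1,1]^n$.
There is $\chi\in\{\pm1\}^n$ with
\[
\Bigl\|\sum_i(\chi_i-x_i)H_i\Bigr\|\le C\sqrt\ell\,\Bigl\|\sum_iV_i\Bigr\|^{1/2}.
\]
\end{theorem}

For rank one this is the form given by \citet{KLS20} to the theorem of
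\citet{MSS15}.
\citet{Bownik23} extended that result to higher rank with the variance
$\sum_i(\tr|H_i|)|H_i|$, which can cost a factor $\sqrt r$.
The order $\sqrt\ell$ cannot be improved.
Indeed, if $H_1,\dotsc,H_n$ are diagonal matrices of size $r=2^n$ whose
diagonals together list all sign patterns, then every signed sum has norm
$n=\sqrt{\log_2r}\,\|\sum_iH_i^2\|^{1/2}$ \citep[compare][]{AS26}.

\section{Tail inequalities governed by the rank of a summand}

\subsection{A generic inequality}

The following inequality makes no assumption on the distributions.

\begin{theorem}\label{thm:generic}
Let $X_1,\dotsc,X_n$ be independent random matrices, let $V_i=V_i(X_i)$ be an
$r$-proxy for $X_i$, and put
\[
\sigma:=\Bigl\|\sum_iV_i\Bigr\|^{1/2},\qquad
F:=\Bigl(\sum_i\|X_i\|_F^2\Bigr)^{1/2},\qquad
w(p):=\sup_{|u|=1}\Bigl\|\sum_i\eps_i\,u^\top X_iu\Bigr\|_{L_p}.
\]
Then for every $p\ge2$,
\[
\Bigl\|\sum_i\eps_iX_i\Bigr\|_{L_p}
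\le C\Bigl(w(p)+\sqrt{\ell}\,\|\sigma\|_{L_p}+e^{-p}\|F\|_{L_p}\Bigr).
\]
\end{theorem}

The proof rests on two lemmas about fixed matrices $H_i$ with $r$-proxies
$V_i$.
In these lemmas, $\sigma$ and $F$ are defined as above with $H_i$ in place of
$X_i$.

The first lemma handles the signs.
As in \citet{BKM26} and \citet{BKNPW26}, we view $Z$ as an operator on
polynomials and split it into a part that raises the degree and a part that
lowers it.
We then orthogonalize the ranges of the $H_i$ in a random order.
This reduces the problem to subspaces of dimension about $rk$, where
Lemma~\ref{lem:outliers} applies with $\rho\approx r$.

\begin{lemma}\label{lem:moments}
For every integer $k\ge1$,
\[
\E\tr Z^{2k}\le F^2\bigl(C(\sigma\sqrt\ell+\Gamma_k)\bigr)^{2k-2}.
\]
\end{lemma}

\begin{proof}
Write vector-valued polynomials as $f=\sum_Tf(T)\eps^T$, where
$\eps^T=\prod_{i\in T}\eps_i$, and give them the $L_2$ inner product.
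Multiplication by $Z$ equals $\mathcal C+\mathcal C^*$, where
$(\mathcal Cf)(T):=\sum_{l\in T}H_lf(T\setminus l)$.
It suffices to prove that
\begin{equation}\label{eq:creation}
\langle\varphi,\mathcal C\psi\rangle
=\sum_T\sum_{l\in T}\varphi(T)^\top H_l\,\psi(T\setminus l)
\le C(\sigma\sqrt\ell+\Gamma_k)
\end{equation}
whenever $\varphi,\psi$ have unit norm and are homogeneous of degrees $m$ and
$m-1$, with $m\le k$.
For then multiplication by $Z$ has at most twice this norm on polynomials of
degree less than $k$.
We apply this to the columns of $Z,\dotsc,Z^{k-1}$ and use
$\E\|Z\|_F^2=F^2$.

Write $H_l=\sum_js_{lj}e_{lj}e_{lj}^\top$, and let $\pi_{lj}$ be the weights of
$V_l$.
Form $\tilde H_l$ by keeping the $j$th term with probability $\pi_{lj}$ and
dividing it by $\pi_{lj}$.
Then
\[
\E\tilde H_l=H_l,\qquad \E\tilde H_l^2=V_l,\qquad \E\rank\tilde H_l\le r.
\]
Also give each $l$ a uniform time $\omega_l\in[0,1]$.
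All these choices are independent.
Let $T_{<l}:=\{j\in T:\omega_j<\omega_l\}$, and let $P_U$ be the orthogonal
projection onto the sum of the ranges of the $\tilde H_j$ with $j\in U$.
In the term of~\eqref{eq:creation} indexed by $(T,l)$ we substitute
\[
H_l=\E\bigl[(I-P_{T_{<l}})\tilde H_l\bigr]+\E\bigl[P_{T_{<l}}H_l\bigr],
\]
which holds because $\tilde H_l$ is independent of $P_{T_{<l}}$.

Consider the first part.
We have
$(I-P_{T_{<l}})\tilde H_l=(P_{T_{<l}\cup\{l\}}-P_{T_{<l}})\tilde H_l$, and for
fixed $T$ the projections in parentheses are mutually orthogonal.
By Cauchy--Schwarz, the first part contributes at most
\[
\Bigl(\sum_T|\varphi(T)|^2\Bigr)^{1/2}
\Bigl(\sum_{T'}\sum_l\E|\tilde H_l\psi(T')|^2\Bigr)^{1/2}\le\sigma .
\]

For the second part, put
$\varphi_U:=\sum_{T\supseteq U}\varphi(T)\eps^{T\setminus U}$, and define
$\psi_U$ in the same way.
Given $\omega_l=\omega$, the set $T_{<l}$ equals a given
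$U\subseteq T\setminus l$ with probability
$a_U(\omega):=\omega^{|U|}(1-\omega)^{m-1-|U|}$.
So the second part contributes exactly
\begin{equation}\label{eq:parallel}
\int_0^1\sum_{|U|<m}a_U(\omega)\,
\E\langle\varphi_U,P_UZ\psi_U\rangle\,d\omega ,
\end{equation}
where the expectation is over $P_U$.

Fix an orthogonal projection $P$.
The matrices
$\bigl(\begin{smallmatrix}0&H_iP\\PH_i&0\end{smallmatrix}\bigr)$ have squares
$H_iPH_i\oplus PH_i^2P$.
They therefore satisfy the hypotheses of Lemma~\ref{lem:outliers} with
$\rho=1+2\rank(P)/k$, and their $\Gamma_k$ is at most that of the $H_i$.
Together with (a), this gives
\[
\|ZP\|_{L_{2k+2}}\le C\bigl(\sigma\sqrt{\log(e\rho)}+\Gamma_k\bigr).
\]
By H\"older's inequality and (b),
\[
\|ZP\varphi_U\|_{L_2}\le\|ZP\|_{L_{2k+2}}\|\varphi_U\|_{L_{2+2/k}}
\le e\,\|ZP\|_{L_{2k+2}}\|\varphi_U\|_{L_2}.
\]
For $P=P_U$ we have $\E\rho\le1+2r$.
Jensen's inequality now yields
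\[
\E\langle\varphi_U,P_UZ\psi_U\rangle
\le C(\sigma\sqrt\ell+\Gamma_k)\|\varphi_U\|_{L_2}\|\psi_U\|_{L_2}.
\]
Finally, the binomial theorem gives $\sum_Ua_U(\omega)\|\psi_U\|_{L_2}^2=1$ and
$\sum_Ua_U(\omega)\|\varphi_U\|_{L_2}^2\le(1-\omega)^{-1}$.
Since $\int_0^1(1-\omega)^{-1/2}d\omega=2$, Cauchy--Schwarz
bounds~\eqref{eq:parallel} by $C(\sigma\sqrt\ell+\Gamma_k)$.
\end{proof}

When the $H_i$ are themselves random, $\Gamma_k$ still contains a supremum over
directions inside the expectation.
Its most difficult part is the largest signed sum of $m$ terms,
\[
L_m:=\max_{|T|\le m}\ \max_{|u|=1}\ \sum_{i\in T}|u^\top H_iu| .
\]
The second lemma says that if $L_m$ is large, then a direction that is bad for
one group of summands can be found in a short list computed from the other
summands.
The length of the list depends on neither $n$ nor $r$.

\begin{lemma}\label{lem:list}
There is a universal $C_1\ge1$ for which the following holds.
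Let $m\ge1$ be an integer and let $A\ge1$.
To each family $(H_i)_{i\in J}$ one can assign a list $\mathcal U_J$ of at most
$(CA)^{40m}$ unit vectors, depending only on that family, with this property.
If $H_1,\dotsc,H_n$ satisfy
\begin{equation}\label{eq:large}
L_m>C_1\sigma\sqrt\ell\qquad\text{and}\qquad AL_m\ge\Gamma_m+e^{-m}F,
\end{equation}
then there are disjoint sets $T_0,T_1$ with $|T_0|+|T_1|\le m$ such that, for
every $J$ with $T_0\subseteq J\subseteq\{1,\dotsc,n\}$, some
$u\in\mathcal U_J$ satisfies
\[
\sum_{i\in T_1}|u^\top H_iu|\ge L_m/32 .
\]
\end{lemma}

\begin{proof}
Let $k:=20m$.
Expand $(\sum_iz_iH_i)^k=\sum_\alpha z^\alpha M_\alpha$ in commuting variables
$z_i$, and put
\[
\nu(U):=\sum_{\alpha:\,\supp\alpha=U}\|M_\alpha\|_F^2 .
\]
This number depends only on $(H_i)_{i\in U}$.
Let $N$ be an integer to be chosen.
Among the sets $U\subseteq J$ with $|U|\le m$, take the $N$ with largest
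$\nu(U)$, or all of them if there are fewer.
For each of these sets and each $s\in\{0,\pm1\}^U$, put into $\mathcal U_J$ a
unit eigenvector of $\sum_{i\in U}s_iH_i$ whose eigenvalue has largest modulus.
Ties are broken by a fixed measurable rule.
The list has at most $3^mN$ elements.

Assume~\eqref{eq:large}, and write $L:=L_m$.
Let the $z_i$ be independent and uniform on the unit circle.
We use Parseval's identity, then (c) for the real and imaginary parts of the
$z_i$, and then Lemma~\ref{lem:moments}:
\[
\sum_U\nu(U)=\E\Bigl\|\Bigl(\sum_iz_iH_i\Bigr)^k\Bigr\|_F^2
\le\E\Bigl\|\sum_iz_iH_i\Bigr\|_{S_{2k}}^{2k}
\le4^k\,\E\tr Z^{2k}\le(C_2AL)^{2k},
\]
with $C_2\ge1$ universal.
Set $N:=\lceil(2C_2A)^{2k}\rceil$.
At most $N$ sets satisfy $\nu(U)\ge(L/2)^{2k}$.
So each such set of size at most $m$ is used in $\mathcal U_J$ whenever it is
contained in $J$.

Choose $T$ with $|T|\le m$ and signs $s_i$ such that $\|K_T\|=L$, where
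$K_U:=\sum_{i\in U}s_iH_i$.
Apply Theorem~\ref{thm:disc} to $(s_iH_i)_{i\in T}$ with all $x_i=-3/4$, and let
$T_1:=\{i\in T:\chi_i=1\}$.
If $C_1$ is large enough, then
\begin{equation}\label{eq:split}
\|K_{T_1}-K_T/8\|\le L/64 .
\end{equation}
In particular $T_0:=T\setminus T_1$ satisfies $\|K_{T_0}\|\ge0.85L$.
By inclusion--exclusion,
\[
K_{T_0}^k=\sum_{U\subseteq T_0}M(U),\qquad
M(U):=\sum_{\supp\alpha=U}s^\alpha M_\alpha
=\sum_{U'\subseteq U}(-1)^{|U\setminus U'|}K_{U'}^k .
\]
Hence some $U\subseteq T_0$ has $\|M(U)\|\ge2^{-m}(0.85L)^k$.
At most $2^k$ multi-indices of degree $k$ have support $U$, so
\[
\nu(U)\ge2^{-k}4^{-m}(0.85L)^{2k}\ge(L/2)^{2k}.
\]
Moreover, some $U'\subseteq U$ has
$\|K_{U'}\|\ge4^{-m/k}\cdot0.85L\ge3L/4$.
Therefore, for every $J\supseteq T_0$, the list $\mathcal U_J$ contains a vector
$u$ with $|u^\top K_{U'}u|\ge3L/4$.
Since $\sum_{i\in T}|u^\top H_iu|\le L$, it follows that
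$|u^\top K_Tu|\ge L/2$.
By~\eqref{eq:split}, $|u^\top K_{T_1}u|\ge L/16-L/64\ge L/32$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Write $w:=w(p)$, $\Lambda:=\|\sum_i\eps_iX_i\|_{L_p}$ and
$B:=\sqrt\ell\,\|\sigma\|_{L_p}+e^{-p}\|F\|_{L_p}$.
We may assume that $w>0$ and $B<\infty$.
Let $k:=\lceil p\rceil$, and compute $\Gamma_k$ and $L_m$ from the $X_i$.
They are at most $n\sigma$, so they belong to $L_p$.
Apply Lemma~\ref{lem:moments} conditionally on the $X_i$.
Since $F^{1/k}a^{1-1/k}\le e\,(e^{-p}F+a)$ for $a\ge0$, we obtain
\begin{equation}\label{eq:step1}
\Lambda\le C\bigl(B+\|\Gamma_k\|_{L_p}\bigr).
\end{equation}

We split $\Gamma_k$ into a peaked and a spread part, in the manner of
\citet{GZ84}.
Let $\theta\in(0,1)$ and $m:=\lceil k/\theta^2\rceil$, and define
\[
\Phi(y):=\max_{|h|\le\theta}\bigl(hy-wh^2/k\bigr).
\]
This function is nonnegative, even and $\theta$-Lipschitz, and $\Phi(0)=0$.
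A vector $h$ in the definition of $\Gamma_k$ has at most $m$ coordinates of
modulus greater than $\theta$.
Therefore
\begin{equation}\label{eq:peaked}
\Gamma_k\le L_m+w+\sup_{|u|=1}\sum_i\Phi(u^\top X_iu).
\end{equation}

\emph{The spread part.}
Fix $u$, and let $\gamma$ be the quantity $\Gamma_k$ for the scalars
$u^\top X_iu$.
By (a), $\|\gamma\|_{L_p}\le Cw$.
If $h\in[-1,1]^n$ and $\sum_ih_i^2=a^2k$, then
$\sum_ih_i\,u^\top X_iu\le(1+a)\gamma$.
Hence
\[
\sum_i\Phi(u^\top X_iu)\le\sup_{a\ge0}\bigl((1+a)\gamma-wa^2\bigr)
=\gamma+\frac{\gamma^2}{4w},
\]
and the expectation of this sum is at most $Cw$.
Symmetrization and contraction, as in (c), now give
\begin{equation}\label{eq:spread}
\Bigl\|\sup_{|u|=1}\sum_i\Phi(u^\top X_iu)\Bigr\|_{L_p}\le Cw+4\theta\Lambda .
\end{equation}

\emph{The peaked part.}
Let $\mathcal E$ be the event that~\eqref{eq:large} holds with
$A=\theta^{-2}$.
Since $\Gamma_m\le2\Gamma_k/\theta$, outside $\mathcal E$ we have
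\begin{equation}\label{eq:off}
L_m\le C_1\sigma\sqrt\ell+2\theta\Gamma_k+e^{-p}F .
\end{equation}
On $\mathcal E$, take $T_0$ and $T_1$ from Lemma~\ref{lem:list}.
A uniformly random set $J\subseteq\{1,\dotsc,n\}$ contains $T_0$ and avoids
$T_1$ with probability at least $2^{-m}$.
In that case some $u\in\mathcal U_J$ satisfies
$|\sum_{i\notin J}\eps_i\,u^\top X_iu|\ge L_m/32$ with probability at least
$2^{-m-1}$ over the signs.
Indeed, it is enough that all terms in $T_1$, and the sum of the remaining
terms, be nonnegative.
Consequently
\[
\E\bigl[(L_m/32)^p\,\mathbf 1_{\mathcal E}\bigr]
\le2^{2m+1}\,\E\sum_{u\in\mathcal U_J}
\Bigl|\sum_{i\notin J}\eps_i\,u^\top X_iu\Bigr|^p
\le2^{2m+1}(CA)^{40m}w^p .
\]
The last step uses (c) and the fact that, given $J$, the list $\mathcal U_J$ is
independent of $(X_i)_{i\notin J}$.
As $m\le4p/\theta^2$, we conclude that
$\|L_m\mathbf 1_{\mathcal E}\|_{L_p}\le C_\theta w$, where $C_\theta$ depends
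only on $\theta$.

Combining this with \eqref{eq:step1}--\eqref{eq:off} gives
\[
\|\Gamma_k\|_{L_p}\le(C+C_\theta)w+CB+C\theta\|\Gamma_k\|_{L_p}.
\]
Choose $\theta$ to be a small universal constant, absorb the last term, and
substitute into~\eqref{eq:step1}.
\end{proof}

\subsection{Some specific bounds}

We now remove the random variance from Theorem~\ref{thm:generic} in three
standard settings.
Each result bounds an $L_t$ norm.
It is also a tail inequality, because $\|Y\|_{L_t}\le a$ implies
$\Pr[\|Y\|>ea]\le e^{-t}$.
The scalar quantity $w(t)$ is as in Theorem~\ref{thm:generic}, and $\kb\ge1$.

\begin{theorem}[Matrix Khintchine bound]\label{thm:gauss}
Let $H_1,\dotsc,H_n$ have rank at most $r$, and suppose that
\[
\Bigl\|\sum_iH_i^2\Bigr\|\le\sigma^2,\qquad
\tr\sum_iH_i^2\le\kb\sigma^2,\qquad
\sup_{|u|=1}\sum_i(u^\top H_iu)^2\le\sigma_*^2 .
\]
If the $g_i$ are independent standard Gaussian variables, then for
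$t\ge2+\log\kb$,
\[
\Bigl\|\sum_ig_iH_i\Bigr\|_{L_t}
\le C\bigl(\sigma\sqrt{\log(er)}+\sigma_*\sqrt t\bigr).
\]
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:generic} to the family that contains $N$ copies of each
$H_i/\sqrt N$, with the squares as proxies.
We have $e^{-t}F\le\sigma$, and $w(t)\le\sigma_*\sqrt t$ by (b).
Let $N\to\infty$, and use the central limit theorem and Fatou's lemma.
\end{proof}

For positive semidefinite summands, the rank is replaced by a trace.

\begin{theorem}[Matrix Chernoff bound]\label{thm:chernoff}
Let $S=\sum_iX_i$, where the $X_i$ are independent.
Suppose that
\[
0\preceq X_i\preceq bI\ \text{ and }\ \tr X_i\le rb\ \text{ almost surely},
\qquad \|\E S\|\le\mu,\qquad \tr\E S\le\kb\mu .
\]
Then for $t\ge2+\log(r\kb)$,
\[
\|S-\E S\|_{L_t}\le C\bigl(\sqrt{b\mu\log(er)}+b\log(er)+w(t)\bigr).
\]
\end{theorem}

\begin{proof}
Let $\Lambda:=\|\sum_i\eps_iX_i\|_{L_t}$, so that
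$\|S-\E S\|_{L_t}\le2\Lambda$.
With the proxies $V_i=bX_i$ we have $\|\sigma\|_{L_t}^2\le b(\mu+2\Lambda)$.
The variable $F^2$ is a sum of independent terms in $[0,rb^2]$, and its mean is
at most $\kb b\mu$.
By the scalar Bernstein inequality,
\[
e^{-2t}\|F\|_{L_t}^2\le Ce^{-2t}(\kb b\mu+trb^2)\le C(b\mu+b^2).
\]
Theorem~\ref{thm:generic} gives
$\Lambda\le C(w(t)+\sqrt{b\ell(\mu+2\Lambda)}+b)$.
Solve this for $\Lambda$.
\end{proof}

\begin{theorem}[Matrix Bernstein bound]\label{thm:bernstein}
Let $S=\sum_iX_i$, where the $X_i$ are independent.
Suppose that
\[
\|X_i\|\le b\ \text{ and }\ \rank X_i\le r\ \text{ almost surely},\qquad
\Bigl\|\sum_i\E X_i^2\Bigr\|\le\bar\sigma^2,\qquad
\tr\sum_i\E X_i^2\le\kb\bar\sigma^2 .
\]
Put $w_2(t):=\sup_{|u|=1}\|\sum_i\eps_i|X_iu|^2\|_{L_t}$.
Then for $t\ge2+\log(r\kb)$,
\[
\|S-\E S\|_{L_t}
\le C\Bigl(\sqrt{(\bar\sigma^2+w_2(t))\log(er)}+b\log(er)+w(t)\Bigr).
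\]
\end{theorem}

\begin{proof}
Use the proxies $V_i=X_i^2$.
Theorem~\ref{thm:chernoff}, applied to the $X_i^2$, gives
$\|\sigma\|_{L_t}^2\le C(\bar\sigma^2+b^2\ell+w_2(t))$.
As in the previous proof, $e^{-t}\|F\|_{L_t}\le C(\bar\sigma+b)$.
Now apply (c) and Theorem~\ref{thm:generic}.
\end{proof}

\subsection{Discussion}\label{sec:discussion}

In their range of $t$, these bounds are never worse than the classical ones,
apart from constants.
In Theorem~\ref{thm:bernstein}, for example, the scalar Bernstein inequality
gives $w(t)\le C(\bar\sigma\sqrt t+bt)$ and
$w_2(t)\le Cb(\bar\sigma\sqrt t+bt)$.
Since $\ell\le t$, we recover the bound $C(\bar\sigma\sqrt t+bt)$.
Any better information about the scalar sums is passed on to the matrix.
The term $w(t)$ cannot be avoided: if the summands have mean zero, it is at most
$2\|S\|_{L_t}$.

Consider the example that \citet{HKZ11} used to show the limits of the
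exponential moment method, in which $X_i=x_ix_i^\top$ with $x_i$ uniform on
$\{\pm1\}^d$.
Here $r=1$, $b=\kb=d$ and $\mu=n$.
Also $w(t)\le C(\sqrt{nt}+t)$, because $(u^\top x_i)^2$ is subexponential.
Theorem~\ref{thm:chernoff} bounds $\|S/n-I\|$ by
$C(\sqrt{(d+t)/n}+(d+t)/n)$ with probability $1-e^{-t}$.
This is the estimate of \citet{LPRT05}, in which $t$ is no longer multiplied by
$d$.

We next show that the logarithm of the rank is necessary.
Let $\gamma_0,\dotsc,\gamma_m$ be anticommuting real symmetric matrices of size
$2^m$ with $\gamma_a^2=I$, and put $H_{ab}:=\gamma_a\otimes\gamma_b$ for
$1\le a,b\le m$.
This is a standard quadratic fermion model.
Write $\gamma(u):=\sum_{a\ge1}u_a\gamma_a$.
If $h\in\R^{m\times m}$ has the singular value decomposition
$\sum_js_ju_jv_j^\top$, then
\[
\sum_{a,b}h_{ab}H_{ab}=\sum_js_j\,\gamma(u_j)\otimes\gamma(v_j).
\]
The matrices $\gamma(u_j)\otimes\gamma(v_j)$ are commuting involutions.
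Conjugation by $\gamma_0\gamma(u_j)\otimes I$ changes the sign of the $j$th and
fixes the others, so all sign patterns occur in their joint spectrum.
The norm of the sum is therefore $\|h\|_{S_1}$.
It follows that
\begin{equation}\label{eq:clifford}
r=\kb=4^m,\qquad \sigma=m,\qquad \sigma_*=\sqrt m,\qquad
\E\Bigl\|\sum_{a,b}g_{ab}H_{ab}\Bigr\|\ge cm^{3/2}.
\end{equation}
Thus $\sigma_*\sqrt{\log\kb}$ has the order of $\sigma$, while the norm has the
order of $\sigma\sqrt{\log r}$.

For the term $b\log(er)$ we use a tensor product, as \citet{BBvH23} did in the
Gaussian case.
Let $x_1,\dotsc,x_m$ be independent and uniform on the unit sphere of $\R^N$,
and let $X_i$ act as $x_ix_i^\top$ on the $i$th factor of $(\R^N)^{\otimes m}$.
Then $\|S\|=m$, $b=1$, $\mu=m/N$, $r=N^{m-1}$ and $\kb=N^m$.
Each $u^\top X_iu$ is a quadratic form in $x_i$ whose matrix is positive
semidefinite with unit trace, so it is subexponential at scale $1/N$.
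For $t=2+\log(r\kb)$ this gives $w(t)\le Cm(\log N)/N$.
Fix $N$ large and let $m\to\infty$.
We see that $\log(er)$ in Theorem~\ref{thm:chernoff} cannot be replaced by any
function that is $o(\log r)$, whatever the constant.

These examples show that the dependence on $r$ is optimal in the worst case.
We do not obtain a two-sided formula for each individual model of large rank.
For summands of large rank that are close to free, the bounds of
\citet{BBvH23} and \citet{BKNPW26} can be smaller than ours, and they also
identify the leading constant.

\subsection{Examples}

\subsubsection{Matrices with independent blocks}

\begin{example}\label{ex:blocks}
Let $X$ be a symmetric $Nr\times Nr$ matrix whose $r\times r$ blocks $X_{ab}$,
$a\le b$, are independent, centered and Gaussian.
The covariance within each block is arbitrary.
Put
\[
\sigma^2:=\max_a\Bigl\|\sum_b\E X_{ab}X_{ab}^\top\Bigr\|,\qquad
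s^2:=\max_{a,b}\ \sup_{|u|=|v|=1}\E(u^\top X_{ab}v)^2 .
\]
Then $X$ is a Gaussian series whose coefficients have rank at most $2r$.
We have $\|\E X^2\|=\sigma^2$, and we may take $\sigma_*^2=2s^2$ and $\kb=Nr$.
Since $s\le\sigma$, Theorem~\ref{thm:gauss} gives
\[
\E\|X\|\le C\bigl(\sigma\sqrt{\log(er)}+s\sqrt{\log(eN)}\bigr).
\]
For $r=1$ this is the bound of \citet{BvH16}, up to constants.
\end{example}

\noindent\textbf{Comparisons.}
Let $X$ be block diagonal, with $N$ independent copies of the matrix
in~\eqref{eq:clifford} on the diagonal and $m\ge3$.
Example~\ref{ex:blocks} gives $C(m^{3/2}+\sqrt{m\log N})$.
This is the correct order for all $m$ and $N$.
The first term is a lower bound by~\eqref{eq:clifford}, and the second is a
lower bound because $\|X\|$ dominates a maximum of $N$ independent Gaussian
variables of variance $m$.
The exponential moment method gives $m^{3/2}+m\sqrt{\log N}$.
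So does the bound $2\sigma+6\kappa\sqrt{\log d}$ of \citet{BKNPW26}, in which
$\kappa^2$ is the largest eigenvalue of the block matrix $[H_jH_i]_{ij}$.
Indeed, testing that matrix on $(H_iu)_i$, with $u$ a random unit vector in one
block, shows that $\kappa\ge m-2$.

\subsubsection{Principal component analysis}

In problems with several outputs, one observation contributes a matrix
$A_iA_i^\top$ to the second moment, where $A_i$ may have many columns.

\begin{example}\label{ex:pca}
Let $A_1,\dotsc,A_n$ be i.i.d.\ rectangular random matrices, with
$\Sigma:=\E A_iA_i^\top$ normalized so that $\|\Sigma\|=1$.
Let $\hat\Sigma_n:=n^{-1}\sum_iA_iA_i^\top$.
Suppose that $\|A_i\|^2\le b$ and $\|A_i\|_F^2\le rb$ almost surely, and that
$\E|A_i^\top u|^4\le K$ for every unit vector $u$.
Note that $b,K\ge1$.
We claim that
\begin{equation}\label{eq:pca}
\E\|\hat\Sigma_n-\Sigma\|
\le C\biggl(\sqrt{\frac{Kb\log(er)}{n}}+\frac{b\log(er)}{n}\biggr).
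\end{equation}
The exponential moment method gives this with $\log(e\tr\Sigma)$ in place of
$\log(er)$, and without $K$.
In~\eqref{eq:pca}, neither the dimension nor the effective rank of $\Sigma$
appears.

Apply Theorem~\ref{thm:chernoff} with $\mu=n$, $\kb=rb$ and
$t=2+\log(r^2b)\le C\ell\log(eb)$.
With $v:=Kn$, Bennett's inequality gives
\[
w(t)\le C\Bigl(\sqrt{vt}+\frac{bt}{\log(e+b^2t/v)}\Bigr).
\]
If $b^2t/v\ge\sqrt b$, the second term is at most $Cb\ell$.
Otherwise it is at most $bt\le(vt\sqrt b)^{1/2}$.
Since $t\sqrt b\le Cb\ell$, in both cases $w(t)\le C(\sqrt{Knb\ell}+b\ell)$.
This proves~\eqref{eq:pca}.
\end{example}

\subsubsection{Approximate matrix multiplication}

If the summands may be selected instead of sampled, Theorem~\ref{thm:disc}
removes the scalar term as well.

\begin{example}
Let $A=[A_1|\dotsb|A_m]$ and $B=[B_1|\dotsb|B_m]$ be rectangular matrices of
norm at most one, divided in the same way into blocks of at most $r$ columns.
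Put $\tau:=1+\sum_i(\|A_i\|^2+\|B_i\|^2)$.
We claim that for each $\delta\in(0,1)$ there are weights $\omega_i\ge0$, at
most $C\tau\log(er)/\delta^2$ of them nonzero, such that
\[
\Bigl\|\sum_i\omega_iA_iB_i^\top-AB^\top\Bigr\|\le\delta .
\]
For $r=1$ this is the stable rank bound of \citet{CNW16}.

Stack $A_i$ on $B_i$ to form $C_i$, and let
$X_i:=\frac12C_iC_i^\top\oplus\frac1{2\tau}\|C_i\|^2$, where the second block is
a scalar.
Discard the $X_i$ that vanish.
We have $\sum_iX_i\preceq I$ and $\rank X_i\le r+1$, and the last diagonal entry
of $X_i$ is $\|X_i\|/\tau$.
Let $\beta:=c\delta^2/\ell$, and choose $j_0\ge0$ so that every $X_i$ has norm
greater than $2^{-j_0-1}\beta$.
For $j=j_0,\dotsc,0$ in turn, apply Theorem~\ref{thm:disc} with $x=0$ to the
current terms of norm at most $2^{-j}\beta$.
Double those with $\chi_i=1$ and delete the others.
As long as the sum of the current terms is at most $2I$, stage $j$ changes it by
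at most $C\sqrt{2^{-j}\beta\ell}$.
For small $c$ the total change is therefore at most $\delta/2$.
The off-diagonal block gives the approximation of $AB^\top$.
At the end every remaining term has norm greater than $\beta$, and the last
diagonal entry shows that these norms sum to at most $2\tau$.
So at most $2\tau/\beta$ terms remain.
\end{example}

\begin{thebibliography}{99}

\bibitem[Abdalla and Zhivotovskiy(2022)]{AZ22}
P.~Abdalla and N.~Zhivotovskiy.
Covariance estimation: optimal dimension-free guarantees for adversarial
corruption and heavy tails. arXiv:2205.08494, 2022.

\bibitem[Ahlswede and Winter(2002)]{AW02}
R.~Ahlswede and A.~Winter.
Strong converse for identification via quantum channels.
\emph{IEEE Trans. Inform. Theory}, 48, 2002.

\bibitem[Akbas and Sra(2026)]{AS26}
E.~Akbas and S.~Sra.
An algebraic matrix Spencer theorem. arXiv:2606.16005, 2026.

\bibitem[Bandeira and van Handel(2016)]{BvH16}
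A.~S. Bandeira and R.~van Handel.
Sharp nonasymptotic bounds on the norm of random matrices with independent
entries. \emph{Ann. Probab.}, 44, 2016.

\bibitem[Bandeira et~al.(2023)]{BBvH23}
A.~S. Bandeira, M.~T. Boedihardjo, and R.~van Handel.
Matrix concentration inequalities and free probability.
\emph{Invent. Math.}, 234, 2023.

\bibitem[Bandeira et~al.(2026)]{BKNPW26}
A.~S. Bandeira, D.~Kunisky, P.~Nizi\'c-Nikolac, L.~Pesenti, and R.~Wang.
Matrix concentration and equivalent operators on Fock spaces.
arXiv:2610.01982, 2026.

\bibitem[Basu et~al.(2026)]{BKM26}
A.~Basu, P.~K. Kothari, and S.~Midha.
Sharp bounds on ground state energy of the SYK model. arXiv:2607.27185, 2026.

\bibitem[Bownik(2023)]{Bownik23}
M.~Bownik.
On Akemann--Weaver conjecture. arXiv:2303.12954, 2023.

\bibitem[Brailovskaya and van Handel(2024)]{BrvH24}
T.~Brailovskaya and R.~van Handel.
Universality and sharp matrix concentration inequalities.
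\emph{Geom. Funct. Anal.}, 34, 2024.

\bibitem[Cohen et~al.(2016)]{CNW16}
M.~B. Cohen, J.~Nelson, and D.~P. Woodruff.
Optimal approximate matrix product in terms of stable rank.
In \emph{ICALP}, 2016.

\bibitem[Dilworth and Montgomery-Smith(1993)]{DMS93}
S.~J. Dilworth and S.~J. Montgomery-Smith.
The distribution of vector-valued Rademacher series.
\emph{Ann. Probab.}, 21, 1993.

\bibitem[Gin\'e and Zinn(1984)]{GZ84}
E.~Gin\'e and J.~Zinn.
Some limit theorems for empirical processes. \emph{Ann. Probab.}, 12, 1984.

\bibitem[Hsu et~al.(2011)]{HKZ11}
D.~Hsu, S.~M. Kakade, and T.~Zhang.
Dimension-free tail inequalities for sums of random matrices.
arXiv preprint, April 2011.

\bibitem[Kathuria(2026)]{Kathuria26}
T.~Kathuria.
A walk from free probability to matrix discrepancy II: Weaver's problem and the
Kadison--Singer conjecture. arXiv:2609.18913, 2026.

\bibitem[Kyng et~al.(2020)]{KLS20}
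R.~Kyng, K.~Luh, and Z.~Song.
Four deviations suffice for rank 1 matrices. \emph{Adv. Math.}, 375, 2020.

\bibitem[Lata{\l}a(2024)]{Latala24}
R.~Lata{\l}a.
On the spectral norm of Rademacher matrices. arXiv:2405.13656, 2024.

\bibitem[Ledoux and Talagrand(1991)]{LT91}
M.~Ledoux and M.~Talagrand.
\emph{Probability in Banach Spaces}. Springer, 1991.

\bibitem[Lehner(1999)]{Lehner99}
F.~Lehner.
Computing norms of free operators with matrix coefficients.
\emph{Amer. J. Math.}, 121, 1999.

\bibitem[Litvak et~al.(2005)]{LPRT05}
A.~E. Litvak, A.~Pajor, M.~Rudelson, and N.~Tomczak-Jaegermann.
Smallest singular value of random matrices and geometry of random polytopes.
\emph{Adv. Math.}, 195, 2005.

\bibitem[Magen and Zouzias(2011)]{MZ11}
A.~Magen and A.~Zouzias.
Low rank matrix-valued Chernoff bounds and approximate matrix multiplication.
In \emph{SODA}, 2011.

\bibitem[Marcus et~al.(2015)]{MSS15}
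A.~W. Marcus, D.~A. Spielman, and N.~Srivastava.
Interlacing families II: mixed characteristic polynomials and the
Kadison--Singer problem. \emph{Ann. of Math.}, 182, 2015.

\bibitem[Minsker(2017)]{Minsker17}
S.~Minsker.
On some extensions of Bernstein's inequality for self-adjoint operators.
\emph{Statist. Probab. Lett.}, 127, 2017.

\bibitem[O'Donnell(2014)]{ODonnell14}
R.~O'Donnell.
\emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[Tikhomirov(2018)]{Tikhomirov18}
K.~Tikhomirov.
Sample covariance matrices of heavy-tailed distributions.
\emph{Int. Math. Res. Not.}, 2018.

\bibitem[Tropp(2012)]{Tropp12}
J.~A. Tropp.
User-friendly tail bounds for sums of random matrices.
\emph{Found. Comput. Math.}, 12, 2012.

\bibitem[Tropp(2018)]{Tropp18}
J.~A. Tropp.
Second-order matrix concentration inequalities.
\emph{Appl. Comput. Harmon. Anal.}, 44, 2018.

\bibitem[Tropp(2026)]{Tropp26}
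J.~A. Tropp.
Comparison theorems for the extreme eigenvalues of a random symmetric matrix.
arXiv:2603.04365, 2026.

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:outliers}}\label{app:outliers}

The exponential moment method amounts to regularizing the largest eigenvalue by
the von Neumann entropy.
We use instead a shifted Bose--Einstein entropy, whose range is only of order
$\log(e\rho)$.
It is less strongly convex, and $\Gamma_k$ pays for the difference.

Assume $\sigma>0$, and set
\[
\ell_0:=\log(e\rho),\quad
\lambda:=\sigma\sqrt{\ell_0}+2\Gamma_k,\quad
\eta:=\frac{\ell_0}{\lambda},\quad
\tau:=\frac{k}{\ell_0},\quad
\delta:=\frac1{\rho\ell_0}\le1 .
\]
Define the strictly convex function $\phi$ on $[0,\infty)$ by $\phi(0)=0$ and
\[
\phi'(x)=\log\frac{(x+\delta)(1+\delta)}{(1+x+\delta)\,\delta},
\qquad\text{so that}\qquad 0\le\phi'\le\log(1+1/\delta)\le2\ell_0 .
\]
Let $N=N(\eps)$ maximize $\eta\tr[N(Z-\sigma I)]-\tr\phi(N)$ over $N\succeq0$
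with $\tr N\le\tau$.
Comparing with the candidates $0$ and $\tau uu^\top$ shows that
\begin{equation}\label{eq:edge}
\max\{\lambda_{\max}(Z),0\}\le\tr(NZ)/\tau+\sigma+2\lambda .
\end{equation}
The optimality conditions provide a number $\mu\ge0$, which vanishes unless
$\tr N=\tau$, with the following property.
The matrix $\Psi:=\eta(Z-\sigma I)-\mu I$ commutes with $N$, equals $\phi'(N)$
on the range of $N$, and is negative semidefinite on its kernel.
In particular $Z\succeq\sigma I$ on the range of $N$, so
$\rank N\le\|Z\|_F^2/\sigma^2$.
Let $\tilde N$ be obtained from $N$ by adding $\delta$ to each nonzero
eigenvalue.
Then
\begin{equation}\label{eq:Ntilde}
\E\tr\tilde N\le\tau+\delta\rho k=2\tau .
\end{equation}

The next lemma controls the effect of changing one sign.
Fix $i$ and all signs other than $\eps_i$, and let superscripts $\pm$ indicate
the value of $\eps_i$.
Put
\[
\Theta:=2\tilde N^++2\tilde N^-,\qquad s_i:=\tr(\Theta H_i^2),\qquad
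\alpha_i:=\tr(NH_iNH_i),\qquad
\theta_i:=\min\{1,8\eta^2(s_i+\alpha_i)\}.
\]

\begin{lemma}\label{lem:flip}
We have
$\tr[H_i(N^+-N^-)]\le
\sum_\pm\theta_i^\pm\bigl(\eta^{-1}+|\tr(H_iN^\pm)|\bigr)$.
\end{lemma}

\begin{proof}
We drop the index $i$.
The claim is clear if $\theta^+=\theta^-=1$.
By symmetry we may assume that $\theta^+<1$.
Let $\Delta:=N^+-N^-$, $\xi:=\tr(H\Delta)$ and
$D:=\tr[\Delta(\Psi^+-\Psi^-)]$.
Since $(\mu^+-\mu^-)\tr\Delta\ge0$, we have $D\le2\eta\xi$.

For $x\ge0$ write $\tilde x:=x+\delta\mathbf 1_{x>0}$.
If $x>y\ge0$, the inequality $\log z\ge1-1/z$ gives
\[
\phi'(x)-\phi'(y)\ge\frac{x-y}{(x+\delta)(1+y+\delta)}
\ge\frac{x-y}{2\tilde x+2\tilde y+xy}.
\]
Let $(e_a)$ be a joint eigenbasis of $N^+$ and $\Psi^+$, with eigenvalues $x_a$
and $\psi_a^+$.
Let $(f_b)$ be one for $N^-$ and $\Psi^-$, with eigenvalues $y_b$ and
$\psi_b^-$.
Then $e_a^\top\Delta f_b=(x_a-y_b)\,e_a^\top f_b$, and so
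\[
D=\sum_{a,b}(x_a-y_b)(\psi_a^+-\psi_b^-)(e_a^\top f_b)^2
\ge\sum_{a,b:\,x_a\ne y_b}
\frac{(e_a^\top\Delta f_b)^2}{2\tilde x_a+2\tilde y_b+x_ay_b}.
\]
In particular $D,\xi\ge0$.
By Cauchy--Schwarz, every symmetric $M$ satisfies
\begin{equation}\label{eq:CS}
(\tr M\Delta)^2\le D\bigl(\tr(\Theta M^2)+\tr(N^+MN^-M)\bigr).
\end{equation}

Let $\beta:=\tr(N^+HN^-H)$.
Taking $M=H$ in~\eqref{eq:CS} gives
\[
\xi\le2\eta(s+\beta),\qquad D\le4\eta^2(s+\beta).
\]
Next take $M=HN^+H\succeq0$.
Then $\tr(N^+M)=\alpha^+$, $\tr(N^-M)=\beta$ and $\tr M\le s/2$.
Hence $\tr(\Theta M^2)\le s\alpha^++s\beta+s^2$ and
$\tr(N^+MN^-M)\le\alpha^+\beta$, and~\eqref{eq:CS} yields
\[
(\beta-\alpha^+)^2\le D\,(s+\alpha^+)(s+\beta).
\]
Writing the left side as $((s+\beta)-(s+\alpha^+))^2$, we deduce that
\[
s+\beta\le(2+D)(s+\alpha^+)\le2(s+\alpha^+)+\tfrac12(s+\beta),
\]
where the last step uses $8\eta^2(s+\alpha^+)<1$.
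Thus $\xi\le8\eta(s+\alpha^+)=\theta^+/\eta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:outliers}]
Let $\Xi:=\sum_i\theta_i$.
Since $\sum_i\theta_i^2\le\Xi$, the definition of $\Gamma_k$ gives
$\sum_i\theta_i|\tr(H_iN)|\le\tau\Gamma_k(1+\Xi/k)$.
Also $\E[\eps_i\tr(H_iN)]=\frac12\E\tr[H_i(N^+-N^-)]$.
So Lemma~\ref{lem:flip} implies
\begin{equation}\label{eq:energy}
\E\tr(NZ)\le\eta^{-1}\E\Xi+\tau\Gamma_k(1+\E\Xi/k).
\end{equation}

It remains to bound $\E\Xi$.
By~\eqref{eq:Ntilde},
\[
8\eta^2\sum_i\E s_i=32\eta^2\,\E\tr\Bigl(\tilde N\sum_iH_i^2\Bigr)
\le64\eta^2\tau\sigma^2\le64k .
\]
Now fix the signs, and let $u,v$ be independent centered Gaussian vectors with
covariance $N$.
A centered Gaussian vector $g$ satisfies
$\E|g|\ge\sqrt{2/\pi}\,(\E|g|^2)^{1/2}$.
Using this twice gives $\E|u^\top H_iv|\ge(2/\pi)\sqrt{\alpha_i}$.
So for every $h\in[0,1]^n$ with $\sum_ih_i^2\le k$,
\[
\sum_ih_i\,\eta\sqrt{\alpha_i}\le\frac\pi2\,\eta\,\Gamma_k\,\E[|u||v|]
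\le\eta\lambda\tau=k .
\]
Let $a_i:=\min\{1,\eta\sqrt{\alpha_i}\}$.
If $\sum_ia_i^2>k$, then $h:=a\,(k/\sum_ia_i^2)^{1/2}$ violates the last
inequality.
Hence $\sum_i\min\{1,\eta^2\alpha_i\}\le k$, and so $\E\Xi\le72k$.

Since $k/\eta=\tau\lambda$, \eqref{eq:edge} and~\eqref{eq:energy} give
$\E\max\{\lambda_{\max}(Z),0\}\le C\lambda$.
The lemma follows, because $-Z$ has the same distribution as $Z$.
\end{proof}

\section{Proof of Theorem~\ref{thm:disc}}\label{app:disc}

We minimize a potential modeled on the formula of \citet{Lehner99} for the edge
of a free semicircular sum.
Potentials of this kind were used for the rank-one problem by
\citet{Kathuria26}.
We also recall, without being able to give precise references, a related
rank-one argument of Ezeunala and Jiang, and announcements by Kathuria and by
Song and Yue of bounds logarithmic in the rank for positive semidefinite
matrices.
We claim no priority for the method or for that case.
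Lemma~\ref{lem:list} needs indefinite matrices and their true variance, so we
give a complete proof.

Write $H_i=\sum_js_{ij}e_{ij}e_{ij}^\top$, let $\pi_{ij}$ be the weights of
$V_i$, and put $D_i:=\sum_j\pi_{ij}e_{ij}e_{ij}^\top$.
Thus $V_i=H_i^2D_i^{-1}$; inverses of singular matrices are taken on their
ranges.
Fix an integer $q\ge2$, and define
\[
K:=200q,\qquad \zeta(x):=K(2-x^2),\qquad
g_i(G):=\|D_i^{1/2}GD_i^{1/2}\|_{S_q}\quad(G\succ0).
\]
Note that $K\le\zeta\le2K$ on $[-1,1]$, and that $g_i$ is increasing in the
semidefinite order.

\begin{lemma}\label{lem:round}
Suppose that a symmetric matrix $M$, a vector $x\in[-1,1]^n$, a number $t$ and a
matrix $G\succ0$ satisfy
\begin{equation}\label{eq:potential}
\mathcal R(x,t,G):=M+\sum_ix_iH_i+G^{-1}+\sum_i\zeta(x_i)g_i(G)V_i-tI\preceq0 .
\end{equation}
Then $M+\sum_i\chi_iH_i\preceq tI$ for some $\chi\in\{\pm1\}^n$.
\end{lemma}

\begin{proof}
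We use induction on $\sum_i\rank H_i$, the case of total rank zero being
trivial.
Discard the $H_i$ that vanish.
For $\delta>0$, minimize $t+\delta\tr G$ over all $(x,t,G)$ that
satisfy~\eqref{eq:potential}.
A minimizer exists, because $t$, $G$ and $G^{-1}$ are bounded on sublevel sets.
It suffices to prove the conclusion with the value of $t$ at the minimizer.
Indeed, we can then let $\delta\to0$, as there are only finitely many sign
vectors.
From now on $(x,t,G)$ is a minimizer, $g_i:=g_i(G)$ and $\zeta_i:=\zeta(x_i)$.

\emph{Two reductions.}
If some $|x_i|=1$, set $\chi_i:=x_i$, add $x_iH_i$ to $M$, and delete the index
$i$.
This preserves~\eqref{eq:potential}, so induction applies.

Next suppose that $Kg_i|s_{ij}|\ge2\pi_{ij}$ for some $i,j$.
Then $x_is_{ij}+\zeta_ig_is_{ij}^2/\pi_{ij}\ge|s_{ij}|$.
Delete the $j$th term from $H_i$, $D_i$ and $V_i$, and add
$|s_{ij}|e_{ij}e_{ij}^\top$ to $M$.
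This does not increase $g_i$, so it preserves~\eqref{eq:potential}.
The signs given by induction work for the original matrices too, since
$\chi_is_{ij}\le|s_{ij}|$.

In the remaining case we have, for every $i$,
\begin{equation}\label{eq:interior}
|x_i|<1\qquad\text{and}\qquad \|H_iD_i^{-1}\|\le\frac2{Kg_i}.
\end{equation}
We show that this contradicts minimality.

\emph{First-order conditions.}
We have $\mathcal R=0$ at the minimizer.
Otherwise, replacing $G^{-1}$ by $G^{-1}-\mathcal R$ would
preserve~\eqref{eq:potential} and decrease $\tr G$.
Increasing $t$ makes~\eqref{eq:potential} strict, so there is a Lagrange
multiplier $\Omega\succeq0$ for which the gradient of
$t+\delta\tr G+\tr(\Omega\mathcal R)$ vanishes.
Put
\[
G_i:=D_i^{1/2}GD_i^{1/2},\qquad
W_i:=\nabla g_i(G)=g_i^{1-q}D_i^{1/2}G_i^{q-1}D_i^{1/2},\qquad
p_i:=\tr(\Omega V_i).
\]
The condition on the derivative in $G$ reads
\begin{equation}\label{eq:KKT}
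G^{-1}\Omega G^{-1}=\delta I+\sum_i\zeta_ip_iW_i .
\end{equation}
In particular $\Omega\succ0$ and $p_i>0$.

Write a variation of $G$ as $\dot G=GYG$.
The derivative of $\mathcal R$ in this direction is $\mathcal T(Y)-Y$, where
$\mathcal T(Y):=\sum_i\zeta_i\tr(W_iGYG)V_i$.
The adjoint $\mathcal T^*$ preserves positive semidefiniteness.
By~\eqref{eq:KKT}, $\mathcal T^*(\Omega)=\Omega-\delta G^2\preceq\beta\Omega$
for some $\beta\in(0,1)$.
So the powers of $\mathcal T^*$ tend to zero, and the derivative of $\mathcal R$
in $G$ is invertible.
The second-order necessary condition for the equality constraint $\mathcal R=0$
therefore applies.
As the objective is linear, it says that $\tr(\Omega\ddot{\mathcal R})\ge0$
whenever $\dot{\mathcal R}=0$.
Here dots denote derivatives at $\theta=0$ along the line
$(x+\theta h,t,G+\theta\dot G)$.

\emph{The second derivative.}
Let
\[
Q:=\tr(\Omega YGY),\qquad Q_i:=\tr(W_i\dot GG^{-1}\dot G).
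\]
By~\eqref{eq:KKT}, $\sum_i\zeta_ip_iQ_i\le Q$.
We claim that
\begin{equation}\label{eq:gdots}
\dot g_i^2\le g_iQ_i\qquad\text{and}\qquad \ddot g_i\le qQ_i .
\end{equation}
The first bound is Cauchy--Schwarz, since $\dot g_i=\tr(W_i\dot G)$ and
$\tr(W_iG)=g_i$.
For the second, differentiate $g_i^q=\tr G_i^q$ twice to get
\[
\ddot g_i\le g_i^{1-q}\sum_{a=0}^{q-2}\tr(G_i^a\dot G_iG_i^{q-2-a}\dot G_i)
\le q\,g_i^{1-q}\tr(G_i^{q-1}\dot G_iG_i^{-1}\dot G_i)\le qQ_i .
\]
The middle step follows, in an eigenbasis of $G_i$, from
$y^az^{q-2-a}+z^ay^{q-2-a}\le y^{q-1}/z+z^{q-1}/y$ for $y,z>0$.
The last step uses $D_i^{1/2}G_i^{-1}D_i^{1/2}\preceq G^{-1}$, which holds
because $G^{1/2}D_i^{1/2}G_i^{-1}D_i^{1/2}G^{1/2}$ is an orthogonal projection.

Now
\[
\tr(\Omega\ddot{\mathcal R})
=2Q+\sum_ip_i\bigl(-2Kg_ih_i^2-4Kx_ih_i\dot g_i+\zeta_i\ddot g_i\bigr),
\]
and $4K|h_i\dot g_i|\le Kg_ih_i^2+4\zeta_iQ_i$ by~\eqref{eq:gdots}.
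So every direction with $\dot{\mathcal R}=0$ satisfies
\begin{equation}\label{eq:second}
K\sum_ip_ig_ih_i^2\le(q+6)\,Q .
\end{equation}

\emph{Counting directions.}
For $(h,y)\in\R^{2n}$ take $Y:=\sum_i(h_iH_i+Kg_iy_iV_i)$.
Then $\dot{\mathcal R}=0$ provided that
\[
y_i=-2x_ih_i+\frac{\zeta_i\dot g_i}{Kg_i}\qquad(i=1,\dotsc,n).
\]
These are $n$ linear equations in $(h,y)$, so they hold on a subspace $E$ of
dimension at least $n$.
On $E$, \eqref{eq:gdots} gives
$\sum_ip_ig_iy_i^2\le8\sum_ip_ig_ih_i^2+4Q/K$.
Combining this with~\eqref{eq:second},
\[
\sum_ip_ig_i(h_i^2+y_i^2)\le\frac{9q+58}{K}\,Q\le0.19\,Q\qquad\text{on }E.
\]
Use the left side as the squared Euclidean norm on $\R^{2n}$.
The form $Q$ is positive semidefinite, so its trace with respect to this norm is
at least $n/0.19>5n$.

On the other hand, $G_i\preceq g_iI$ implies $H_iGH_i\preceq g_iV_i$.
The matrix $H_iD_i^{-1}$ commutes with $V_i$, so~\eqref{eq:interior} then gives
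$V_iGV_i\preceq4V_i/(K^2g_i)$.
The same trace, computed in the coordinate basis, is therefore
\[
\sum_i\frac{\tr(\Omega H_iGH_i)+K^2g_i^2\tr(\Omega V_iGV_i)}{p_ig_i}\le5n .
\]
This contradiction completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Let $\sigma^2:=\|\sum_iV_i\|$, which we may assume to be positive.
Replace $H_i$ by $H_i\oplus(-H_i)$, which has the $2r$-proxy $V_i\oplus V_i$.
It then suffices to bound the largest eigenvalue.
Take $q:=\max\{2,\lceil\log(2r)\rceil\}$, so that
$g_i(zI)\le z(2r)^{1/q}\le ez$ for $z>0$.
Condition~\eqref{eq:potential} holds with
\[
M=-\sum_ix_iH_i,\qquad G=zI,\qquad t=\frac1z+2eKz\sigma^2 .
\]
The best choice of $z$ gives $t=2\sqrt{2eK}\,\sigma\le C\sigma\sqrt\ell$, and
Lemma~\ref{lem:round} provides the signs.
\end{proof}

\end{document}
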